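# Optimal shrinkage and eigenvector distributions for large covariance matrices under Lindeberg's condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the eigenvectors of $\mathcal Q=\Sigma^{1/2}XX^\top\Sigma^{1/2}$ when the dimension is comparable to the sample size. The matrix $\Sigma$ is well conditioned but otherwise arbitrary, and the i.i.d. entries of $X$ satisfy only Lindeberg's condition. This allows every centered law with finite variance, and sparse matrices whose mean degree diverges arbitrarily slowly. We prove quantum unique ergodicity for all but a vanishing fraction of the eigenvectors. Hence almost every optimal shrinker converges to its Ledoit–Péché value and can be estimated from the data. We also show that a typical eigenvector has Gaussian principal component scores, and conditionally Gaussian components in arbitrary deterministic directions. The covariance of these components is identified under $2+\varepsilon$ moments, and in two further cases when $\Sigma$ is diagonal.

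## 1. Introduction

When the dimension $p$ is comparable to the sample size $n$, the sample covariance matrix $\mathcal Q$ estimates the population covariance matrix $\Sigma$ badly. Stein [30] proposed to keep the eigenvectors $u_i$ of $\mathcal Q$ and change only the eigenvalues, which gives estimators $\widetilde\Sigma=\sum_i\varphi_iu_iu_i^\top$. For each of the twelve losses tabulated in [16, Appendix A], the best shrinker $\varphi_i$ is an explicit smooth function of overlaps
$$u_i^\top\ell(\Sigma)u_i,\tag{1.1}$$
where $\ell$ is a power or the logarithm. On the null space of $\mathcal Q$, the overlaps are replaced by their average. Stein's problem is therefore a question about individual eigenvectors.

The predicted limit of (1.1) involves only the deformed Marchenko–Pastur (MP) law, which holds under Lindeberg's condition. The known proofs that individual overlaps converge need much more, because they rest on uniform local laws. Such laws fail under Lindeberg's condition, since sparse data have localized eigenvectors inside the bulk. We show that the prediction nevertheless holds for almost every eigenvector, with no hypothesis on the entries beyond the one needed for the MP law.

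### 1.1. Related works on shrinkage estimation

Ledoit and Péché [22] computed averages of (1.1) over macroscopic spectral windows, and Ledoit and Wolf [23] built estimators on their formula. Donoho, Gavish and Johnstone [17] treated finite-rank perturbations of the identity.

Ding, Li and Yang [16], our starting point, proved that each overlap converges. They assume moments of all orders, a vanishing third moment, and regular edges and bulk. Lin and Pan [24] obtained rates, and Nykyforchyn [26] obtained optimal Hilbert–Schmidt bounds in the bulk for complex data. Both assume moments of all orders.

### 1.2. Related works on eigenvector distributions

The Gaussian limit in [16] uses the eigenvector moment flow [12] and the anisotropic local law [21]. That law was recently extended to dependent coordinates whose quadratic forms concentrate with overwhelming probability [25].

Work with few moments has concentrated on matrices with independent entries. Aggarwal [1] proved bulk eigenvalue universality for Wigner matrices with $2+\varepsilon$ moments. With infinite variance, eigenvector entries need not be Gaussian [2]. For sparse graphs, Gaussian eigenvectors were obtained in [11] for degree at least $n^\varepsilon$. The delocalization theory of [5] needs a degree growing like a power of $\log n$; see [6, 20] for recent developments. Eigenvalue universality for sparse regular graphs is treated in [10, 19].

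### 1.3. An overview of the results and main ideas

Theorems 2.3, 2.6 and 3.1 give the convergence of the shrinkers, quantum unique ergodicity (QUE), and consistent estimators. They hold for arbitrary $\Sigma$ under Lindeberg's condition. Theorem 2.4 gives the eigenvector distribution. Unlike the results of [16], these statements are averaged over the index, and they say nothing about outliers.

There are two main ideas.

*A stopped Brownian motion in the spectral parameter.* Lindeberg's condition gives errors $o(1)$ with no rate, and these cannot be summed over $\log n$ scales. A non-diagonal $\Sigma$ also destroys the tree recursion available for sparse graphs. We run a planar Brownian motion in the spectral parameter and stop it where the local law first begins to fail. The resolvent equations are then needed only at this one point. There, optional stopping shows that exceptional rows and columns carry negligible spectral mass.

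*A hidden unitary symmetry.* On the microscopic scale, a $T\times T$ block of the resolvent is invariant in law under $O(T)$. Removing one sample reveals a second copy of $O(T)$, and the two copies generate $SU(T)$. This symmetry forces the Gaussian law, without Dyson Brownian motion or moment matching.

Several ingredients come from earlier work:

- Energy averages of harmonic functions were used on trees in [3]; see also [7].
- Deriving QUE from a product of two resolvents follows [15].
- Microscopic limits of random Herglotz functions and their Cauchy law appear in [4].
- The link between Cauchy matrices and circular ensembles of scattering matrices appears in [13].
- Recovering a point process from the corners of an invariant matrix follows [9].
- Appendix D combines the method of characteristics [25, 29] with a column-by-column martingale as in [14].

**Outline.** Section 2 states the main results, Section 3 gives the estimators, and Section 4 states the local laws. The proofs are in Appendices A–E.

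**Notations.** We write $\langle A\rangle=n^{-1}\operatorname{tr}A$. Convergence of random variables is in probability unless stated otherwise, and is uniform in matrix indices. "W.h.p." means with probability $1-o(1)$. The constants $C$ and $c_1$ may change from line to line. A Herglotz function is an analytic map from $\mathbb C_+$ to $\overline{\mathbb C_+}$.

A sequence $\xi$ is uniformly integrable (UI) if $\lim_{L\to\infty}\limsup_n\mathbb E[|\xi|;|\xi|>L]=0$. By Cauchy–Schwarz,
$$\xi\ge0\text{ UI},\quad \xi'\ge0\text{ bounded in }L^1\quad\Longrightarrow\quad\sqrt{\xi\xi'}\text{ UI}.\tag{1.2}$$

## 2. Main results

### 2.1. The model and assumptions

**Assumption 2.1.**

1. $p/n\to c\in(0,\infty)$.
2. The $p\times n$ matrix $X$ has i.i.d. real entries, whose law may depend on $n$. They satisfy $\mathbb Ex_{11}=0$, $\mathbb Ex_{11}^2=1/n$ and
$$n\,\mathbb E[x_{11}^2;|x_{11}|>\varepsilon]\to0\quad\text{for every }\varepsilon>0.\tag{2.1}$$
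3. $\Sigma$ is deterministic and symmetric, with spectrum in $[\tau,\tau^{-1}]$ for a fixed $\tau>0$. Its spectral distribution converges weakly to a measure $\varpi$.

Let $Y=\Sigma^{1/2}X$, $\mathcal Q=YY^\top$ and $\mathsf K=\min(p,n)$. Write
$$Y=\sum_{i\le\mathsf K}s_iu_iw_i^\top,\qquad\lambda_i=s_i^2,\qquad\lambda_1\ge\lambda_2\ge\cdots.$$
The vector $w_i$ lists the normalized scores of the $i$-th principal component. Signs, and bases of degenerate singular subspaces, are chosen uniformly at random.

The deformed MP law $\varrho$ is the probability measure whose Stieltjes transform $m(z)$ solves
$$z=-\frac1m+c\int\frac{\sigma\,\varpi(d\sigma)}{1+m\sigma}.\tag{2.2}$$

**Lemma 2.2** ([8, Chapter 4], [27], [28]). *The spectral distribution of $Y^\top Y$ converges weakly in probability to $\varrho$. The function $m$ extends continuously to $\overline{\mathbb C_+}\setminus\{0\}$, and at each such $z$ any solution of (2.2) in $\mathbb C_+$ equals $m(z)$. On $(0,\infty)$, the law $\varrho$ has mass $\min(1,c)$ and density $\varrho(x)=\operatorname{Im}m(x)/\pi$.*

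Let $\mathcal B=\{x>0:\varrho(x)>0\}$ be the bulk. Put $\gamma(t)=\inf\{x\ge0:\varrho((x,\infty))\le t\}$ and $\gamma_i=\gamma(i/n)$. For $x\in\mathcal B$ define
$$\Phi(x)=\frac{c\,\Sigma}{x|1+m(x)\Sigma|^2},\qquad\vartheta(\ell,x)=\int\frac{c\,\sigma\,\ell(\sigma)}{x|1+m(x)\sigma|^2}\,\varpi(d\sigma).$$
Off $\mathcal B$, put $\Phi=I$ and $\vartheta=\int\ell\,d\varpi$. Taking imaginary parts in (2.2), before and after multiplying by $m$, gives for $x\in\mathcal B$
$$\vartheta(\sigma,x)=\frac1{x|m(x)|^2},\qquad\vartheta(1,x)=1.\tag{2.3}$$
In particular, $\vartheta(\ell,x)$ is always an average of $\ell$.

### 2.2. Limits of the optimal shrinkers

**Theorem 2.3.** *Under Assumption 2.1, for every continuous $\ell$ on $[\tau,\tau^{-1}]$,*
$$\frac1n\sum_{i\le\mathsf K}\mathbb E\big|u_i^\top\ell(\Sigma)u_i-\vartheta(\ell,\gamma_i)\big|^2\to0.$$

Thus the overlaps converge individually in $L^2$ outside a deterministic set of $o(n)$ indices.

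### 2.3. Eigenvector distributions and quantum unique ergodicity

**Theorem 2.4.** *Suppose Assumption 2.1 holds. Fix $L,T,r$, and let $V=(v_1,\dots,v_r)$ consist of deterministic unit vectors in $\mathbb R^p$. Let $i$ be uniform on $\{1,\dots,\mathsf K-L\}$ and independent of everything else. Let $\mathcal N_1,\dots,\mathcal N_L$ be independent standard Gaussian vectors in $\mathbb R^r$.*

*(a) The array $(\sqrt n\,w_{i+a}(\mu))_{a\le L,\,\mu\le T}$ converges in law to an array of independent standard Gaussians.*

*(b) Every subsequence has a further subsequence along which $(\sqrt p\,V^\top u_{i+a})_{a\le L}$ converges in law to $(\Omega^{1/2}\mathcal N_a)_{a\le L}$. The random matrix $\Omega\succeq0$ is independent of the $\mathcal N_a$ and does not depend on $L$.*

*(c) Suppose one of the following holds:*

1. *$\sup_n\mathbb E|\sqrt n\,x_{11}|^{2+\varepsilon}<\infty$ for some $\varepsilon>0$;*
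2. *$\Sigma$ is diagonal and the $v_b$ are coordinate vectors;*
3. *$\Sigma$ is diagonal and $x_{11}$ has a symmetric law.*

*Then the bounded-Lipschitz distance between the laws of*
$$\big(\sqrt p\,V^\top u_{i+a}\big)_{a\le L}\quad\text{and}\quad\big((V^\top\Phi(\lambda_i)V)^{1/2}\mathcal N_a\big)_{a\le L}$$
*tends to zero.*

*(d) The rescaled gaps $(n\varrho(\lambda_i)(\lambda_{i+a-1}-\lambda_{i+a}))_{a\le L}$ converge in law to $L$ consecutive gaps of the $\mathrm{Sine}_1$ process.*

Here $\mathrm{Sine}_1$ is the scaling limit, with unit intensity, of the eigenangles of the circular orthogonal ensemble (COE). Part (d) is a by-product of the proof, which needs the limiting points to be simple.

**Remark 2.5.** Case 1 of (c) gives the limit law of [16], averaged over the index, for arbitrary $\Sigma$ and several directions at once. Outside the three cases of (c), we do not identify $\Omega$, and we do not exclude that it is degenerate.

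**Theorem 2.6** (Quantum unique ergodicity). *Suppose Assumption 2.1 holds. Let $I\subset\mathcal B$ be compact, let $A$ be deterministic and real symmetric with $\|A\|\le1$, and let $\delta_n\downarrow0$. Then*
$$\frac1n\,\mathbb E\sum_{i:\lambda_i\in I}\ \sum_{j:|\lambda_j-\lambda_i|\le\delta_n}\Big|u_i^\top Au_j-\frac{\delta_{ij}}p\operatorname{tr}A\Phi(\lambda_i)\Big|^2\to0.$$

**Remark 2.7.** For $\Sigma=I$, condition (2.1) is already necessary for the MP law [31].

Exceptional eigenvectors do occur under (2.1). Take $\Sigma=I$, and let each entry be $\pm d^{-1/2}$ with total probability $d/n$ and zero otherwise, where $1\ll d\le(\log n)^{1/3}$. For $1\le k=O(d)$, the bipartite graph of $X$ has $ne^{-O(d^2)}\to\infty$ isolated stars with $k$ leaves in expectation. Each star gives an eigenvalue $k/d$ with an eigenvector supported on $k$ coordinates.

## 3. Data-driven estimators for the shrinkers

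We use a minimum distance estimator in the spirit of [18, 23]. Among probability measures on $[\tau,\tau^{-1}]$, choose $\hat\varpi$ to minimize, up to $1/n$, the Lévy distance between the MP law with parameters $(\hat\varpi,p/n)$ and the spectral distribution of $Y^\top Y$. Let $\hat\vartheta_i(\ell)$ be $\vartheta(\ell,\gamma_i)$ computed with these parameters.

**Theorem 3.1.** *Under Assumption 2.1, for every continuous $\ell$,*
$$\frac1n\sum_{i\le\mathsf K}\mathbb E\big|\hat\vartheta_i(\ell)-u_i^\top\ell(\Sigma)u_i\big|^2\to0.$$

If $c>1$, the average overlap over $i>n$ is consistently estimated by $(p\int\ell\,d\hat\varpi-\sum_{i\le n}\hat\vartheta_i(\ell))/(p-n)$, because all $p$ overlaps sum to $\operatorname{tr}\ell(\Sigma)$. If $c\le1$, there are only $o(p)$ such indices. For each of the twelve losses, substituting these estimates into the formula for $\varphi_i$ therefore gives an estimator $\widehat\Sigma$ with $p^{-1}\|\widehat\Sigma-\widetilde\Sigma\|_F^2\to0$. Here $\widetilde\Sigma$ is the finite-sample oracle.

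## 4. Proof strategy and the local laws

We work with
$$H=\begin{pmatrix}0&Y\\Y^\top&0\end{pmatrix},\qquad G(z)=(H-z)^{-1}=\begin{pmatrix}G_1&G_{12}\\G_{21}&G_2\end{pmatrix},\qquad R=\Sigma^{1/2}G_1\Sigma^{1/2}.$$
Latin indices label the rows of $Y$ and Greek indices its columns $y_\mu$. Vectors in $\mathbb R^p$ and $\mathbb R^n$ are embedded in $\mathbb R^{p+n}$. Let $G^{(\mu)}$ be the resolvent with $y_\mu$ set to zero. With $y=y_\mu$, the Schur complement formula gives
$$G_{\mu\mu}=\frac{-1}{z+y^\top G_1^{(\mu)}y},\qquad G_{12}e_\mu=-G_{\mu\mu}G_1^{(\mu)}y,\qquad G_1=G_1^{(\mu)}+G_{\mu\mu}G_1^{(\mu)}yy^\top G_1^{(\mu)}.\tag{4.1}$$
If $G'$ is the resolvent after one row or column of $X$ is set to zero, then $G-G'$ has rank at most two. This bound and the Ward identity read
$$\|G-G'\|_1\le4/\operatorname{Im}z,\qquad\operatorname{Im}G=(\operatorname{Im}z)\,GG^*,\tag{4.2}$$
where $\|\cdot\|_1$ is the trace norm.

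Put $\mathfrak m(z)=zm(z^2)$ and $M(z)=-(z+\mathfrak m(z)\Sigma)^{-1}$. A *bulk interval* is a compact interval $J\subset(0,\infty)$ with $E^2\in\mathcal B$ for all $E\in J$. At such $E$,
$$M\Sigma M^*=\Phi(E^2)/c,\qquad\operatorname{Im}M=(\operatorname{Im}\mathfrak m)\,\Phi(E^2)/c.\tag{4.3}$$

In the next three statements, Assumption 2.1 holds and $J$ is a bulk interval. The energy $E$ is uniform on $J$ and independent of $X$. We put $z=E+\mathrm i\eta$, where $\eta\to0$ and $n\eta\to\infty$ at arbitrary rates.

**Proposition 4.1** (Local law at a typical energy).

*(a) For deterministic $A$ of bounded norm, $G_{\mu\mu}-\mathfrak m\to0$ and $y_\mu^\top AG_1^{(\mu)}y_\mu-\langle AM\Sigma\rangle\to0$.*

*(b) There is a constant $C$ such that $\mathbb E[\operatorname{Im}f;\operatorname{Im}f>C]\to0$ for $f=R_{kk}$ and $f=G_{\mu\mu}$.*

*(c) If $\Sigma$ is diagonal, then $G_{kl}-M_{kl}\to0$.*

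**Corollary 4.2** (Delocalization). *Let $\psi_i=\Sigma^{1/2}u_i$ or $\psi_i=w_i$. For every $L_n\to\infty$,*
$$\mathbb E\sum_{i:s_i\in J}\psi_i(k)^2\,\mathbf 1(n\psi_i(k)^2>L_n)\to0.$$

**Proposition 4.3** (Anisotropic law). *In each case of Theorem 2.4(c), $V^\top(\operatorname{Im}G_1-\operatorname{Im}M)V\to0$.*

Deleting a fixed number of columns and rescaling by $1+O(1/n)$ preserves Assumption 2.1. So these statements and Theorem 2.6 also hold for such minors.

Appendix B proves Proposition 4.1 and Corollary 4.2. Appendix C deduces QUE and the results on shrinkers, and Appendix D proves Proposition 4.3. QUE and delocalization imply that a fresh sample has Gaussian overlaps with the eigenvectors near $E$. This is the input for the symmetry argument of Appendix E.

## Appendix A. Preliminary lemmas

**Lemma A.1.** *Let $x$ be a row or column of $X$, and let $B$ be an independent matrix with $\mathbb E\|B\|_F^2=o(n^2)$. If $B_{kk}$ is UI for a uniformly random index $k$, then $\mathbb E|x^\top Bx-\langle B\rangle|\to0$.*

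*Proof.* The off-diagonal part has second moment at most $2n^{-2}\mathbb E\|B\|_F^2$. In $\sum_k(x_k^2-n^{-1})B_{kk}$, the terms with $|B_{kk}|>L$ have small total $L^1$ norm by uniform integrability. In the other terms, split $x_k^2$ according to whether $|x_k|\le\varepsilon$, and center both parts. The first part has variance $O(L^2\varepsilon^2)$. The second tends to zero in $L^1$ by (2.1). ∎

Let $Z_t$ be a planar Brownian motion started at $z_0\in\mathbb C_+$ and independent of $X$. Let $\zeta$ be its position at a stopping time no later than the exit time from a compact subset of $\mathbb C_+$. The stopping time and the functions below may depend on $X$ and $n$.

**Lemma A.2.**

*(a) If $f$ is Herglotz, then $\mathbb E[\operatorname{Im}f(\zeta)\mid X]=\operatorname{Im}f(z_0)$ and $\mathbb E[|f(\zeta)|^{1/2}\mid X]\le\sqrt2\,|f(z_0)|^{1/2}$.*

*(b) If $f$ is analytic on $\mathbb C_+$, $f(z_0)\to0$ and $\mathbb E|\operatorname{Im}f(\zeta)|\to0$, then $f(\zeta)\to0$.*

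*(c) If $f$ is Herglotz, $|f(z_0)|\le C$, and $|f(\zeta)|\le C$ w.h.p., then $\mathbb E[\operatorname{Im}f(\zeta);|f(\zeta)|>C]\to0$.*

*Proof.* (a) Apply optional stopping to the harmonic functions $\operatorname{Im}f$ and $\operatorname{Re}\sqrt{-\mathrm if}\ge|f|^{1/2}/\sqrt2$.

(b) This is Kolmogorov's weak-type inequality. Condition on $X$, and write $f(Z_t)-f(z_0)=U_t+\mathrm iV_t$. These two martingales have the same quadratic variation. Let $a$ be the conditional mean of $|V|$ at the stopping time, so that $\mathbb Ea\to0$. The probability that $|V|$ reaches $\varepsilon$ is at most $a/\varepsilon$. If we also stop at that moment, then $\mathbb EU^2=\mathbb EV^2\le\varepsilon a$. Hence $\mathbb P(|f(\zeta)-f(z_0)|>2\varepsilon\mid X)\le2a/\varepsilon$.

(c) On $\overline{\mathbb C_+}$, the map $\phi(w)=w/(1-\mathrm i\varepsilon w)$ satisfies $|\phi|\le1/\varepsilon$ and $|\phi(w)-w|\le\varepsilon|w|^2$. Optional stopping for $f$ and for $\phi\circ f$ gives
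$$\mathbb E\operatorname{Im}f(\zeta)\le\mathbb E\operatorname{Im}\phi(f(\zeta))+\varepsilon C^2\le\mathbb E[\operatorname{Im}f(\zeta);|f(\zeta)|\le C]+2\varepsilon C^2+\varepsilon^{-1}\mathbb P(|f(\zeta)|>C).$$
Let $n\to\infty$ and then $\varepsilon\to0$. ∎

By polarization, $a^\top Gb$ and $\langle AG_1\rangle$ are linear combinations of boundedly many Herglotz functions. We use this without further comment.

## Appendix B. Proof of the local law

### B.1. Proof of Proposition 4.1

Choose a bulk interval $J'$ containing $J$ in its interior. Choose $\eta_0,c_0\in(0,1)$ such that $\operatorname{Im}\mathfrak m(z)\ge c_0$ and $\operatorname{Im}(\mathfrak m(z)/z)\ge c_0$ on $J'+\mathrm i[0,2\eta_0]$. Start $Z_t$ at a fixed $z_0\in J+\mathrm i\eta_0$, and let $t_*$ be its exit time from $\mathcal D=J'+\mathrm i[\eta,2\eta_0]$. Put
$$\Lambda(z)=\frac1n\sum_\mu\min\big(1,|G_{\mu\mu}(z)-\mathfrak m(z)|\big),\qquad g(z)=\frac{-1}{z+\langle\Sigma G_1(z)\rangle}.$$
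At $z_0$ all resolvents are bounded. So (4.1), (4.2) and Lemma A.1 give $G_{\mu\mu}(z_0)-g(z_0)\to0$ in $L^1$. Averaging over $\mu$ and using Lemma 2.2, we get $\Lambda(z_0)\to0$.

Fix a small $\delta>0$, and let $\theta$ be an independent uniform variable on $[\delta,2\delta]$. Define
$$t_\theta=t_*\wedge\inf\{t:\Lambda(Z_t)\ge\theta\},\qquad\zeta=Z_{t_\theta}.$$
Then $\Lambda(\zeta)\le2\delta$ w.h.p. A prime denotes the same objects after one given row or column of $X$ is set to zero. Thus $(G',\zeta')$ is independent of that row or column, and $\Lambda'(\zeta')\le2\delta$ w.h.p.

**Step 1: changing the stopping point.** We claim that, for a Herglotz function $f$ depending on $X$ with $f(z_0)$ tight,
$$f(\zeta)-f(\zeta')\to0.\tag{B.1}$$
By (4.2), $|\Lambda-\Lambda'|\le\epsilon:=4/(n\eta)$ on $\mathcal D$. So both stopping times lie between $t_{\theta-\epsilon}$ and $t_{\theta+\epsilon}$.

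Put $\tilde f=(f-\mathrm i)/(f+\mathrm i)$ and $Q(\theta)=\mathbb E[|\tilde f(Z_{t_\theta})|^2\mid X,\theta]$. The function $Q$ is nondecreasing with values in $[0,1]$. Orthogonality of martingale increments gives
$$\mathbb E\big[|\tilde f(\zeta)-\tilde f(\zeta')|^2\mid X,\theta\big]\le4\big(Q(\theta+\epsilon)-Q(\theta-\epsilon)\big).$$
The average over $\theta$ is at most $8\epsilon/\delta\to0$. Since $f(\zeta)$ and $f(\zeta')$ are tight by Lemma A.2(a), (B.1) follows.

**Step 2: rows.** Set row $k$ to zero. Then $H=H'+ab^\top+ba^\top$, where $a=\Sigma^{1/2}e_k$ and $b\in\mathbb R^n$ is that row. At $\zeta'$, put $\alpha=a^\top G'a$, $\beta=a^\top G'b$ and $\gamma=b^\top G'b$. The Woodbury formula gives
$$\frac1{R_{kk}(\zeta')}=\frac{(1+\beta)^2}\alpha-\gamma.$$
By the Ward identity and Lemma A.2(a), $\mathbb E|\beta|^2\le\mathbb E\operatorname{Im}\alpha/(n\eta)\to0$ and $\gamma$ is tight. For the same reasons,
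$$\mathbb E\|\operatorname{Im}G'(\zeta')\|_F^2\le Cn/\eta=o(n^2).\tag{B.2}$$
Truncating the diagonal entries of $\operatorname{Im}G_2'$ at $1$ can only decrease $\operatorname{Im}\gamma=b^\top(\operatorname{Im}G_2')b$. Lemma A.1 applies to the truncated matrix and gives $\operatorname{Im}\gamma\ge c_0-3\delta$ w.h.p. Since $\operatorname{Im}(1/\alpha)\le0$,
$$|R_{kk}(\zeta')|^{-1}\ge|1+\beta|^2\operatorname{Im}\frac\gamma{(1+\beta)^2}\ge\frac{c_0}2\quad\text{w.h.p.}$$
By (B.1), $|R_{kk}(\zeta)|\le C$ w.h.p.

**Step 3: columns.** Now set column $\mu$ to zero, and let $k$ be a uniformly random row index. By Step 2, (B.1) and (4.2), $|R'_{kk}(\zeta')|\le C$ w.h.p. So $\operatorname{Im}R'_{kk}(\zeta')$ is UI by Lemma A.2(c).

For a real matrix $A$ of bounded norm, consider
$$f(z)=y_\mu^\top AG_1'(z)y_\mu-\langle AG_1'(z)\Sigma\rangle.$$
Its imaginary part at $\zeta'$ is $x^\top Bx-\langle B\rangle$, where $x$ is the removed column of $X$ and $B=\Sigma^{1/2}A(\operatorname{Im}G_1')\Sigma^{1/2}$. With $a=A^\top\Sigma^{1/2}e_k$,
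$$|B_{kk}|^2\le\operatorname{Im}R'_{kk}\cdot a^\top(\operatorname{Im}G'_1)a.$$
The last factor is bounded in $L^1$ by Lemma A.2(a), so $B_{kk}$ is UI by (1.2).

The bound (B.2) also holds for this minor. So Lemma A.1 gives $\mathbb E|\operatorname{Im}f(\zeta')|\to0$, and it also gives $f(z_0)\to0$. Hence $f(\zeta')\to0$ by Lemma A.2(b). By (B.1) and (4.2),
$$y_\mu^\top AG_1^{(\mu)}(\zeta)y_\mu-\langle AG_1(\zeta)\Sigma\rangle\to0.\tag{B.3}$$

Taking $A=I$ gives $1/G_{\mu\mu}(\zeta)-1/g(\zeta)\to0$. When $\Lambda(\zeta)\le2\delta$, at least half of the $G_{\mu\mu}(\zeta)$ lie within $4\delta$ of $\mathfrak m(\zeta)$. Therefore
$$|g(\zeta)-\mathfrak m(\zeta)|\le5\delta\ \text{ w.h.p.},\qquad G_{\mu\mu}(\zeta)-g(\zeta)\to0.\tag{B.4}$$
By Lemma A.2(c), $\operatorname{Im}G_{\mu\mu}(\zeta)$ is UI.

**Step 4: averaging over columns.** Put $f_\mu=y_\mu^\top AG_{12}e_\mu$. From $G(H-z)=I$,
$$\bar f:=\frac1n\sum_\mu f_\mu=\langle A(I+zG_1)\rangle.$$
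By (4.1), (B.3) and (B.4), $f_\mu+g\langle AG_1\Sigma\rangle\to0$ at $\zeta$. Moreover,
$$|\operatorname{Im}f_\mu|^2\le\operatorname{Im}G_{\mu\mu}\cdot y_\mu^\top A(\operatorname{Im}G_1)A^\top y_\mu,$$
so $\operatorname{Im}f_\mu(\zeta)$ is UI by (1.2). Thus $\mathbb E|\operatorname{Im}(f_1-f_2)(\zeta)|\to0$. By exchangeability, $\mathbb E|\operatorname{Im}(f_1-\bar f)(\zeta)|\to0$.

At $z_0$ we have $|f_\mu|\le C\|y_\mu\|$, so the same reasoning gives $(f_1-\bar f)(z_0)\to0$. Lemma A.2(b) now gives $(f_1-\bar f)(\zeta)\to0$. With everything evaluated at $\zeta$, this says
$$\langle AG_1(\zeta+g\Sigma)\rangle+\langle A\rangle\to0.\tag{B.5}$$
By linearity, (B.3) and (B.5) also hold for complex $A$.

**Step 5: closing the equation.** For $\omega\in\mathbb C_+$, let $e(\omega)$ be the left side of (B.5) with $(\omega-\Sigma)^{-1}A$ in place of $A$. Set $e=0$ when the inequality in (B.4) fails.

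The function $e$ is analytic, and $e(\omega)\to0$ for each $\omega$. By Lemma A.2(a), $\mathbb E|e(\omega)|^{1/2}$ is locally bounded. So $\mathbb E|e(\omega)|^{1/4}\to0$ locally boundedly. Since $|e|^{1/4}$ is subharmonic, $e\to0$ uniformly on compact sets.

For small $\delta$, the point $\omega=-\zeta/g$ lies w.h.p. in a fixed compact subset of $\mathbb C_+$. Substituting it gives
$$\langle AG_1\rangle+\langle A(\zeta+g\Sigma)^{-1}\rangle\to0.\tag{B.6}$$
With $A=\Sigma$, this says that $g/\zeta$ solves (2.2) at $\zeta^2$ up to an error tending to zero. By compactness and the uniqueness in Lemma 2.2, $g(\zeta)-\mathfrak m(\zeta)\to0$.

**Step 6: conclusion.** By (B.4), $\Lambda(\zeta)\to0$. But $\Lambda(\zeta)\ge\delta$ whenever $t_\theta<t_*$. Hence $\zeta=Z_{t_*}$ w.h.p. The exit point $Z_{t_*}$ is independent of $X$, and its law has a density bounded below on $J+\mathrm i\eta$, uniformly in $n$.

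Part (a) now follows from (B.3), (B.4) and (B.6). Part (b) follows from Step 2, (B.4) and Lemma A.2(c) at $Z_{t_*}$.

For (c), work at $Z_{t_*}$, set row $k$ to zero, and use the notation of Step 2. Step 4 with $f_\mu=G_{\mu\mu}$ gives $\langle G_2\rangle-\mathfrak m\to0$. Step 3 with rows and columns exchanged then gives $b^\top G'b-\mathfrak m\to0$. For diagonal $\Sigma$ and $l\ne k$,
$$G_{kk}=\frac{-1}{z+\Sigma_{kk}\,b^\top G'b},\qquad G_{kl}=-G_{kk}\Sigma_{kk}^{1/2}\,b^\top G'e_l.$$
The last factor tends to zero for the same reason as $\beta$. ∎

### B.2. Proof of Corollary 4.2

Take $\eta=\min(L_n,n)^{1/2}/n$, and let $f$ be the corresponding diagonal entry of $R$ or $G_2$. Then
$$\operatorname{Im}f(E+\mathrm i\eta)\ge\frac1{4\eta}\sum_{i:|s_i-E|\le\eta}\psi_i(k)^2.$$
If one of these terms has $n\psi_i(k)^2>L_n$, the right side is at least $\sqrt{L_n}/4$. So the sum in the corollary is at most $2\int_{J'}\operatorname{Im}f\,\mathbf 1(\operatorname{Im}f>C)\,dE$. Apply Proposition 4.1(b) on $J'$. ∎

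## Appendix C. Proofs of the results on QUE and shrinkers

### C.1. Proof of Theorem 2.6

Let $z=E+\mathrm i\eta$ be as in Proposition 4.1, with $\eta\gg\delta_n$. For any vector $a$ independent of $E$, integration over $E$ gives
$$\mathbb E\,\eta\|Ga\|^2\le C\,\mathbb E\|a\|^2.\tag{C.1}$$
Let $B,W$ be deterministic $p\times p$ matrices of bounded norm. Put
$$\Psi=G_1B,\qquad\Psi'=G_1^{(\mu)}B,\qquad r_\mu=e_\mu^\top G_{21}B,\qquad t_\mu=\eta\,r_\mu\Psi^*Wy_\mu.$$
Since $\eta\|r_\mu\|^2\le C\operatorname{Im}G_{\mu\mu}$, the variable $t_\mu$ is UI by Proposition 4.1(b), (C.1) and (1.2).

By (4.1), $r_\mu=-G_{\mu\mu}y_\mu^\top\Psi'$ and $\Psi=\Psi'-G_1^{(\mu)}y_\mu r_\mu$. Hence
$$t_\mu=-G_{\mu\mu}\,\eta\,y_\mu^\top\Psi'\Psi'^*Wy_\mu-\eta\|r_\mu\|^2\,y_\mu^\top G_1^{(\mu)*}Wy_\mu.$$
We have $0\preceq\eta\Psi'\Psi'^*\preceq C\operatorname{Im}G_1^{(\mu)}$. So Lemma A.1 applies to the first quadratic form, exactly as in Step 3 above. Removing the prime from its trace costs $O(1/(n\eta))$, by a rank bound. Proposition 4.1(a) handles the second form. Thus
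$$t_\mu+\mathfrak m\,\eta\langle\Psi^*W\Sigma\Psi\rangle+\eta\|r_\mu\|^2\langle M^*W\Sigma\rangle\to0.$$
All three terms are UI, so the convergence holds in $L^1$ and we may average over $\mu$.

Since $YG_{21}B=B+z\Psi$, the average of $t_\mu$ is $\eta\langle\Psi^*W(B+z\Psi)\rangle$. The term $\eta\langle\Psi^*WB\rangle$ is $O(\sqrt\eta)$ in $L^1$. We obtain
$$\eta\langle\Psi^*W(z+\mathfrak m\Sigma)\Psi\rangle+\langle M^*W\Sigma\rangle\,\frac\eta n\|G_{21}B\|_F^2\to0\quad\text{in }L^1.\tag{C.2}$$
The left side is linear in $W$ and bounded by $C\|W\|\operatorname{Im}(\langle G_1\rangle+\langle G_2\rangle)$. Approximating by functions piecewise constant in $E$, we may therefore take $W=AM(E)$. With $\vartheta_A(E)=\langle AM\Sigma M^*\rangle$, this gives
$$\big|\eta\langle G_1^*AG_1BB^*\rangle\big|\le\|B\|^2|\vartheta_A(E)|\operatorname{Im}\langle G_2\rangle+o_{L^1}(1).\tag{C.3}$$

The functions $\vartheta_A$ are equicontinuous on $J$. By (2.3) and (4.3), $\vartheta_I\to1$ and $\vartheta_A(E)=p^{-1}\operatorname{tr}A\Phi(E^2)+o(1)$.

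Fix $\varepsilon>0$. Let $\chi\ge0$ be Lipschitz, supported in $J$ on a short interval around $E_0$ on which $\vartheta_A$ varies by at most $\varepsilon$. Put $A_0=A-\vartheta_A(E_0)I$. Apply (C.3) to $A_0$, with $BB^*$ equal in turn to the positive and negative parts of $A_0$. Since $\operatorname{Im}\langle G_2\rangle-\operatorname{Im}\mathfrak m\to0$ in $L^1$,
$$\mathbb E\int\chi(E)\,\big|\eta\langle G_1^*A_0G_1A_0\rangle\big|\,dE\le C\varepsilon\int\chi+o(1).$$
Uniformly in real $s,s'$,
$$\operatorname{Re}\int\frac{\eta\,\chi(E)\,dE}{(s-\bar z)(s'-z)}=\chi(s)\frac{4\pi\eta^2}{(s-s')^2+4\eta^2}+O(\sqrt\eta).$$
Indeed, the main term is the exact value with $\chi(E)$ replaced by $\chi(s)$, and Cauchy–Schwarz bounds the difference.

Expand the trace in an eigenbasis of $H$. The errors contribute $O(\sqrt\eta)\langle A_0^2\rangle$, and all main terms are nonnegative. Keeping the terms with $s=s_i$, $s'=s_j$ and $|s_i-s_j|\le\eta$ gives
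$$\frac1n\,\mathbb E\sum_i\chi(s_i)\sum_{j:|s_j-s_i|\le\eta}(u_i^\top A_0u_j)^2\le C\varepsilon\int\chi+o(1).$$
Replacing $\vartheta_A(E_0)$ by $\vartheta_A(s_i)$ costs $O(\varepsilon^2)$ for each $i$. Sum over a partition of unity and let $\varepsilon\to0$. ∎

### C.2. Proofs of Theorems 2.3 and 3.1

For almost every $t\in(0,\min(1,c))$ we have $\gamma(t)\in\mathcal B$, and then $\lambda_{\lceil tn\rceil}\to\gamma(t)$ by Lemma 2.2. The function $\vartheta(\ell,\cdot)$ is bounded, and it is continuous on $\mathcal B$. Also, $p^{-1}\operatorname{tr}\ell(\Sigma)\Phi(x)\to\vartheta(\ell,x)$ locally uniformly on $\mathcal B$. Theorem 2.3 follows from Theorem 2.6 with $A=\ell(\Sigma)$, by exhausting $\mathcal B$ with compact sets.

The MP law depends weakly continuously on $(\varpi,c)$. For fixed $c$ it determines $\varpi$, because (2.2) determines $\int\sigma(1+m\sigma)^{-1}\varpi(d\sigma)$ on an open set of values of $m$. By compactness, $\hat\varpi\to\varpi$.

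If $\gamma(t)\in\mathcal B$, the estimated quantile converges to $\gamma(t)$. By Hurwitz's theorem, the estimated equation (2.2) at that quantile has a root converging to $m(\gamma(t))\in\mathbb C_+$. By uniqueness, this root is the estimated Stieltjes transform. So $\hat\vartheta_{\lceil tn\rceil}(\ell)\to\vartheta(\ell,\gamma(t))$. Dominated convergence and Theorem 2.3 give Theorem 3.1. ∎

## Appendix D. Proof of the anisotropic law

Case 2 of Proposition 4.3 is Proposition 4.1(c). In the other two cases, polarization reduces us to a single unit vector $v$.

### D.1. Symmetric entries

The law of $(E,G_1)$ is invariant under conjugating $G_1$ by a diagonal matrix of independent random signs. After this conjugation, the diagonal part of $v^\top(\operatorname{Im}G_1)v$ is $v^\top(\operatorname{Im}M)v+o_{L^1}(1)$, by Proposition 4.1(b,c). The off-diagonal part has conditional variance $2\sum_{k\ne l}v_k^2v_l^2(\operatorname{Im}G_{kl})^2$.

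Recall that $(\operatorname{Im}G_{kl})^2\le\operatorname{Im}G_{kk}\operatorname{Im}G_{ll}$. The terms with both factors at most $C$ are negligible by part (c), and the other terms are negligible by part (b).

### D.2. Entries with $2+\varepsilon$ moments

Choose $q\in(1,2]$ with $\sup_n\mathbb E|\sqrt n\,x_{11}|^{2q}<\infty$. It suffices to treat a fixed $E\in J$. Let $x_\mu$ be the columns of $X$, let $b=\Sigma^{-1/2}v$, and define
$$\mathcal R_k(\theta)=\Big(\sum_{\mu>k}x_\mu x_\mu^\top-z^2\Sigma^{-1}-\theta\Big)^{-1},\qquad g_k=\frac{-1}{1+\langle\mathcal R_k\rangle},\qquad\phi_k=\big(\langle\mathcal R_k\rangle,\ b^\top\mathcal R_kb\big).$$
With $\mathfrak g=E\,\mathfrak m(E)$, we have
$$\mathcal R_0(0)=R/z,\qquad\mathcal R_n(\mathfrak g)=\Sigma^{1/2}M\Sigma^{1/2}/z+o(1),\qquad g_n(\mathfrak g)\to\mathfrak g.$$
So it suffices to prove $\phi_0(0)-\phi_*\to0$, where $\phi_*=\phi_n(\mathfrak g)$.

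Put $\eta(\theta)=\operatorname{Im}\theta+2E\tau\eta$. Where this is positive,
$$\operatorname{Im}\mathcal R_k\succeq\eta(\theta)\,\mathcal R_k\mathcal R_k^*.\tag{D.1}$$
Hence each component $\phi$ of $\phi_k$ satisfies $|\partial_\theta\phi|\le\operatorname{Im}\phi/\eta(\theta)$.

Let $D=\{w:|w-\mathfrak g|\le\operatorname{Im}\mathfrak g/2\}$ and $D_k=(k/n)D$. Fix $\delta$ so small that $|\phi_k-\phi_*|\le3\delta$ implies $g_k\in D$ and $\operatorname{Im}\langle\mathcal R_k\rangle\ge c_1$.

Fix a small $\epsilon>0$; the constants below may depend on it. The *scales* are $n$, then $\lfloor\epsilon n\rfloor$, then successive halves until we first reach a value at most $n\eta$, and finally $0$. We show inductively that
$$\Lambda_k:=\sup_{D_k}|\phi_k-\phi_*|\le\delta$$
at all scales $k\le\epsilon n$.

**One block of columns.** Let $k>k'$ be consecutive scales. Condition on the columns $\mu>k$, and assume the induction hypothesis up to scale $k$. Take $\theta_k$ with $|\phi_k(\theta_k)-\phi_*|\le\delta$. For $k'\le l\le k$ put
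$$g=g_k(\theta_k),\qquad\theta_l=\theta_k-(k-l)g/n,\qquad d_l=|\phi_l(\theta_l)-\phi_k(\theta_k)|.$$
Assume that $\eta(\theta_l)\ge c_1k/n$ and $|\theta_l|\le Ck/n$ for these $l$. We claim that, for some $s=s(q)>0$,
$$\mathbb P(d_{k'}>Ck^{-s})\le Ck^{-3s}.\tag{D.2}$$

Reveal the columns $x_k,x_{k-1},\dots$ in turn, and stop if $d_l>\delta$. Before stopping, write $x=x_l$ and $\mathcal R=\mathcal R_l(\theta_{l-1})$, and let $A\in\{I/n,\,bb^\top\}$. Put $a_l=\|A^{1/2}\mathcal Rx\|^2$ and $\Delta_l=x^\top\mathcal Rx-\langle\mathcal R\rangle$. Conditionally on the columns already revealed, three estimates hold.

(i) $\|a_l\|_{L^q}\le C/k$. This follows from the Marcinkiewicz–Zygmund inequality for linear forms, Minkowski's inequality and (D.1).

(ii) $\mathbb E|\Delta_l|^q\le Ck^{1-q}$. The off-diagonal part has variance at most $C/k$ by (D.1). By the von Bahr–Esseen inequality, the diagonal part contributes at most $Cn^{-q}\operatorname{tr}|\mathcal R|^q$.

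To bound this trace, take $k/n\le t\le\epsilon$ and a scale $\hat k\ge k$ comparable to $nt$. Then $\mathcal R^{-1}$ differs from $\mathcal R_{\hat k}(\hat k\mathfrak g/n)^{-1}$ by a matrix of rank at most $\hat k$ plus a scalar $O(t)$. By (D.1) and the induction hypothesis, $\|\mathcal R_{\hat k}(\hat k\mathfrak g/n)\|_F^2\le Cn/t$. So $\mathcal R^{-1}$ has at most $Cnt$ singular values below $t$. This count is trivial for $t>\epsilon$. Summing over dyadic $t$ gives $\operatorname{tr}|\mathcal R|^q\le Cn(n/k)^{q-1}$.

(iii) $\operatorname{Im}x^\top\mathcal Rx\ge c_1$ outside an event of probability $Ce^{-c_1k}$. To see this, let $B=\operatorname{Im}\mathcal R$, so that $\operatorname{tr}B\asymp n$ and $\|B\|\le Cn/k$. For a large constant $L$, let $\mathcal I$ be the set of coordinates of $x$ of size at most $L/\sqrt n$. By Hoeffding's inequality, $\sum_{j\in\mathcal I}B_{jj}\ge\operatorname{tr}B/2$ outside probability $e^{-c_1k}$.

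Condition on $\mathcal I$ and on the remaining coordinates. Then $\|B^{1/2}x\|$ has second moment at least $\sum_{j\in\mathcal I}B_{jj}/(2n)$. It is a convex Lipschitz function of bounded independent variables. By Talagrand's inequality, it has Gaussian concentration on the scale $k^{-1/2}$. This proves (iii).

On the event in (iii), the resolvent identity and the rank-one formula give
$$\operatorname{tr}A\big[\mathcal R_{l-1}(\theta_{l-1})-\mathcal R_l(\theta_l)\big]=g\big(x^\top\mathcal RA\mathcal Rx-\langle\mathcal RA\mathcal R\rangle\big)+O\big(k^{-2}+a_l(\min(1,|\Delta_l|)+d_l+k^{-1})\big).$$
The first term is a martingale difference. By (i) and the inequalities of Doob and von Bahr–Esseen, the maximum of its partial sums has $L^q$ norm $O(k^{1/q-1})$. Similarly, $\sum_la_l\le C$ outside probability $Ck^{1-q}$. By (i), (ii) and Hölder's inequality, $\sum_la_l\min(1,|\Delta_l|)$ has mean $O(k^{-(q-1)^2/q})$. Markov's and Gronwall's inequalities now show that the process is not stopped and that (D.2) holds.

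**Iteration.** Let $k\le\epsilon n$ and $\theta\in D_{k'}$. The map $w\mapsto\theta+(k-k')g_k(w)/n$ sends $D_k$ into itself. By Brouwer's theorem it has a fixed point $\theta_k$, and the corresponding path $\theta_l$ ends at $\theta$.

Cover $D_k$ by a net of mesh $k^{1-s}/n$, which has $O(k^{2s})$ points. Apply (D.2) at all net points that satisfy its hypotheses. The derivative bound after (D.1) lets us replace $\theta_k$ by the nearest net point. Hence
$$\Lambda_{k'}\le\Lambda_k+Ck^{-s}\quad\text{outside an event of probability }Ck^{-s}.$$

For the first block, note that $\mathfrak g$ is an isolated zero of $\lim_n(w-g_n(w))$. By Rouché's theorem, the fixed point equation has a solution within $o_\epsilon(1)$ of $\mathfrak g$, where $o_\epsilon(1)\to0$ as $\epsilon\to0$. The same net argument gives $\Lambda_{\lfloor\epsilon n\rfloor}\le o_\epsilon(1)+Cn^{-s}$ w.h.p.

The errors and the failure probabilities sum to $O((n\eta)^{-s})\to0$. This closes the induction and gives $\Lambda_0\le o_\epsilon(1)+o(1)$ w.h.p. Let $\epsilon\to0$. ∎

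## Appendix E. Proof of Theorem 2.4

### E.1. Microscopic limits

Let $E$ be uniform on a bulk interval $J$, and write $\mathfrak m=\mathfrak m(E)$. Put
$$\xi_j=n(s_j-E),\qquad\chi_j=\sqrt n\,V^\top u_j,\qquad h_j=\sqrt n\,(w_j(\mu))_{\mu\le T}.$$
Let $\Xi=\sum_j\delta_{\xi_j}$. For $z=E+\zeta/n$ with $\zeta\in\mathbb C_+$, define three matrix-valued Herglotz functions of $\zeta$:

- $F$ is the matrix of $G(z)$ on the vectors $v_1,\dots,v_r,e_1,\dots,e_T$, where the $e_\mu$ are column indices.
- $F'$ is the matrix of $G^{(1)}(z)$ on $v_1,\dots,v_r,y_1,e_2,\dots,e_T$.
- $F''$ is the matrix, on $v_1,\dots,v_r,y_1,\dots,y_T$, of the resolvent with columns $1,\dots,T$ set to zero.

In $F'$ and $F''$, we add $z$ to each diagonal entry that belongs to some $y_\mu$. The last $T$ indices are called *channels*. If $1$ denotes the first channel and $a,b\ne1$, the Schur complement formula gives
$$F_{11}=-1/F'_{11},\qquad F_{1a}=F'_{1a}/F'_{11},\qquad F_{ab}=F'_{ab}-F'_{a1}F'_{1b}/F'_{11}.\tag{E.1}$$
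The same formulas, applied to the block of all channels, express $F$ through $F''$.

Integration over $E$ gives, for every interval $I$,
$$\mathbb E\sum_{\xi_j\in I}(1+|\chi_j|^2+|h_j|^2)\le C|I|.\tag{E.2}$$
The values of $F,F',F''$ at $\zeta=\mathrm i$ are tight, by the Poisson formula for the harmonic function used in Lemma A.2(a). Herglotz functions with bounded value at $\mathrm i$ form a normal family.

So, along a subsequence, $E$, the three functions and the marked point processes of $Y$ and its minors converge jointly in law, for all $T$. We keep the same notation for the limits. The measure in the Nevanlinna representation of $F$ is
$$\nu=\frac12\sum_j\binom{\chi_j}{h_j}\binom{\chi_j}{h_j}^{\!\top}\delta_{\xi_j},$$
and similarly for $F'$ and $F''$.

Proposition 4.1 holds for every sequence $n\eta\to\infty$. So $F_{\mu\mu}(\mathrm iy)\to\mathfrak m$ in probability as $y\to\infty$. By the Ward identity and exchangeability, every other entry in a channel row has second moment $O(1/y)$. By (E.1), the same limits hold for $F'$ and $F''$, with $-1/\mathfrak m$ in place of $\mathfrak m$ in the channels $y_\mu$.

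These limits rule out a linear term in the channel rows. Therefore, for each of the three functions and each channel $\mu$,
$$F_{a\mu}(\zeta)=F_{a\mu}(\mathrm i\infty)+\lim_{y\to\infty}\int\Big(\frac1{x-\zeta}-\frac1{x-\mathrm iy}\Big)\nu_{a\mu}(dx).\tag{E.3}$$
So each function is determined by $E$, its measure, and its block $F_{VV}$ on $v_1,\dots,v_r$.

### E.2. The scores are Gaussian

Consider a minor with a fixed number of columns removed, and a bounded window of its points $\xi_j$. For a removed column, $\sqrt n\,u_j^\top y_\mu=\sqrt n\,(\Sigma^{1/2}u_j)^\top x_\mu$. Conditionally on the minor, these variables have covariance $u_j^\top\Sigma u_{j'}$. By Theorem 2.6 and (2.3), this covariance is asymptotic to $|\mathfrak m|^{-2}\delta_{jj'}$. Corollary 4.2 and (2.1) verify the hypothesis of the Lindeberg–Feller theorem. Hence, in the limit,

> $(\ast)$ given $E$, the marks of the vectors $y_\mu$ are i.i.d. $\mathcal N(0,|\mathfrak m|^{-2})$ and independent of all data of the minor.

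By (E.3), the law of $(E,F'')$ is invariant under $O(T)$ acting on the channels. By the block form of (E.1), so is the law of $(E,F)$.

At finite $n$, the columns are exchangeable and the $w_j$ are orthonormal. So $T^{-1}h_j^\top h_{j'}$ is the mean of a sample, drawn without replacement, from a population with mean $\delta_{jj'}$. Corollary 4.2 allows us to truncate this population, and Chebyshev's inequality then applies. Thus, in the limit,
$$T^{-1}h_j^\top h_{j'}\to\delta_{jj'}\quad\text{as }T\to\infty.$$
In particular, $2T^{-1}\sum_{\mu\le T}\nu_{\mu\mu}\to\Xi$ vaguely.

Rotate $T'$ channels by an independent Haar matrix, keep the first $T$ of them, and let $T'\to\infty$. The rotation does not change $F_{VV}$ or the sum of the $\nu_{\mu\mu}$. The retained coordinates of the rotated $h_j$ become independent standard Gaussians. We conclude that

> $(\ast\ast)$ the law of $(E,\Xi,F)$ is unchanged if the $h_j$ in $\nu$ are replaced by i.i.d. standard Gaussian vectors $g_j$, independent of $(E,F_{VV},(\xi_j,\chi_j)_j)$.

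### E.3. The unitary symmetry

Let $\omega_\mu\in\mathbb C_+$ be the limit of the diagonal entry of channel $\mu$ at $\mathrm i\infty$. Normalize each channel by subtracting $\operatorname{Re}\omega_\mu$ from that entry and dividing its row and column by $\sqrt{\operatorname{Im}\omega_\mu}$. Write the normalized $F$ as $\begin{pmatrix}F_{VV}&f^\top\\f&K\end{pmatrix}$, and put
$$S=(K-\mathrm i)(K+\mathrm i)^{-1},\qquad t=(K+\mathrm i)^{-1}f.$$
Define $S',t'$ from $F'$ in the same way.

Apply $(\ast)$ and $(\ast\ast)$ to the minor without column 1. The marks of all channels of $F'$ can then be taken independent and Gaussian. Multiple points cause no difficulty: by rotation invariance of the marks of $y_1$, their joint law with the other marks enters only through the measure of the minor and the multiplicities.

Since $\operatorname{Im}(-1/\mathfrak m)=\operatorname{Im}\mathfrak m/|\mathfrak m|^2$, all normalized channels have the same variance. So, given $E$, both $(S,t)$ and $(S',t')$ are invariant in law under
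$$(S,t)\mapsto(USU^\top,Ut),\qquad U\in O(T).$$

We next compare the two pairs. For $\mathsf q\in\mathbb C^{r+T}$, let $\mathsf p=F\mathsf q$. In each channel, put
$$\alpha^+_\mu=\frac{\mathsf p_\mu-\omega_\mu\mathsf q_\mu}{\sqrt{\operatorname{Im}\omega_\mu}},\qquad\alpha^-_\mu=\frac{\mathsf p_\mu-\bar\omega_\mu\mathsf q_\mu}{\sqrt{\operatorname{Im}\omega_\mu}}.$$
Then $\alpha^+=S\alpha^-+2\mathrm i\,t\,\mathsf q_V$, and this relation characterizes $(S,t)$.

By (E.1), the graph of $F$ is obtained from that of $F'$ by $(\mathsf q_1,\mathsf p_1)=(\mathsf p'_1,-\mathsf q'_1)$, with all other coordinates unchanged. Here $\omega_1=\mathfrak m$ and $\omega_1'=-1/\mathfrak m$. With $e^{\mathrm i\alpha}=-\mathfrak m/|\mathfrak m|$, we get $\alpha_1^\pm=e^{\pm\mathrm i\alpha}\alpha_1'^\pm$. Therefore
$$(S,t)=(DS'D,Dt'),\qquad D=\operatorname{diag}(e^{\mathrm i\alpha},1,\dots,1).$$

For almost every $E$, the unitary matrices that preserve the conditional law of $(S,t)$ form a closed group. It contains both $O(T)$ and $DO(T)D^{-1}$. Writing $e_{ab}$ for the matrix units, its Lie algebra contains $e_{1b}-e_{b1}$ and $e^{\mathrm i\alpha}e_{1b}-e^{-\mathrm i\alpha}e_{b1}$.

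Since $\operatorname{Im}\mathfrak m>0$, we have $\sin\alpha\ne0$. So the Lie algebra contains $\mathrm i(e_{1b}+e_{b1})$. Permutations and commutators then generate $\mathfrak{su}(T)$. Hence the conditional law of $(S,t)$ is invariant under $SU(T)$.

By (E.2), $0$ is almost surely not a point of $\Xi$. From now on, evaluate at $\zeta=0$. Then $K$ and $f$ are real, and $S$ is symmetric and unitary. The symmetry has two consequences.

*First, given $E$, the matrix $S$ has the COE law.* The group $SU(T)$ acts transitively on symmetric unitary matrices with a given determinant. So it suffices to show that $\det S$ is uniform on the circle.

Shifting $E$ by $x/n$ changes its law by $o(1)$ in total variation. Hence $\mathbb E[(\det S(x))^k\mid E]$ does not depend on $x\in\mathbb R$. By the Poisson formula, it equals $\mathbb E[(\det S(\mathrm iy))^k\mid E]$. For $k\ge1$, this tends to zero as $y\to\infty$, because $S(\mathrm iy)\to0$.

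*Second, given $(E,K)$, the real $T\times r$ matrix $B=(K^2+1)^{-1/2}f$ is invariant in law under left multiplication by $SO(T)$.* Indeed, $P=(K^2+1)^{1/2}(K+\mathrm i)^{-1}$ is symmetric and unitary, with $P^2=S$ and $t=PB$. For $O\in SO(T)$, the matrix $POP^{-1}\in SU(T)$ fixes $S$ and sends $B$ to $OB$. A law invariant under a compact group has conditional laws invariant under the stabilizers, which proves the claim.

### E.4. Recovering the eigenvectors

Use the Gaussian version in $(\ast\ast)$, and put $\kappa=1/(2\operatorname{Im}\mathfrak m)$. By (E.2), $\sum_j(1+|\chi_j|^2)\xi_j^{-2}<\infty$ almost surely. So (E.3) gives
$$K=k_0I+\kappa\sum_j\frac{g_jg_j^\top-I}{\xi_j},\qquad f=\kappa\sqrt{\operatorname{Im}\mathfrak m}\,\sum_j\frac{g_j\chi_j^\top}{\xi_j}.$$
The series converge in conditional $L^2$, and the random number $k_0$ does not depend on $T$.

Let $T\to\infty$. The vectors $g_j/\sqrt T$ become orthonormal. The terms with $|\xi_j|>N$ contribute to $K/T$ a matrix whose squared Frobenius norm has conditional mean at most $4\kappa^2\sum_{|\xi_j|>N}\xi_j^{-2}$. By Weyl's inequality, the eigenvalues of $K/T$ away from zero converge to the points $\kappa/\xi_j$.

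The eigenvalues of $K$ are $-\cot(\theta/2)$, where $\theta$ runs over the eigenangles of the COE matrix $S$. Therefore, given $E$, the process $\Xi$ is $\mathrm{Sine}_1$ with intensity $1/(\pi\kappa)=2E\varrho(E^2)$.

In particular, $\Xi$ is simple. So $\nu$ determines each $h_j$ up to sign, and the signs are uniform by convention. By $(\ast\ast)$, the $h_j$ are i.i.d. standard Gaussian and independent of $(E,\Xi)$.

By simplicity, the unit eigenvector $o_j$ of $K$ with eigenvalue near $T\kappa/\xi_j$ satisfies $\|o_j\mp g_j/\sqrt T\|\to0$. Also, $\|f\|_F^2/T$ is tight and $f^\top g_j/T\to\kappa\sqrt{\operatorname{Im}\mathfrak m}\,\chi_j/\xi_j$. Hence, up to sign,
$$\sqrt T\,B^\top o_j\to\sqrt{\operatorname{Im}\mathfrak m}\;\chi_j.\tag{E.4}$$

Now choose the $o_j$ as functions of $K$, and use the rotation invariance of $B$. Given $(E,K,B^\top B)$, finitely many of the vectors $\sqrt T B^\top o_j$ are distributed as $(B^\top B)^{1/2}$ times columns of a fixed-size block of $\sqrt T\,O$, where $O$ is a Haar matrix. That block converges to an array of independent standard Gaussians. By (E.4), $B^\top B$ is then tight.

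Pass to a subsequence in $T$, and let $\Omega_0$ be the limit of $B^\top B/\operatorname{Im}\mathfrak m$. We obtain, jointly with $(E,\Xi)$,
$$(\chi_j)_j\overset d=(\Omega_0^{1/2}\mathcal N_j)_j,\tag{E.5}$$
where the $\mathcal N_j$ are i.i.d. standard Gaussian and independent of $(E,\Xi,\Omega_0)$.

It remains to identify $\Omega_0$ in the cases of part (c). By (C.1) and Fatou's lemma, $\operatorname{Im}F_{VV}(\mathrm iy)$ is bounded in $L^1$ uniformly in $y$. So $F_{VV}$ has no linear term, and
$$\operatorname{Im}F_{VV}(\mathrm iy)=\frac12\sum_j\frac y{\xi_j^2+y^2}\,\chi_j\chi_j^\top.$$
The weights are at most $1/y$. Their total tends to $\operatorname{Im}\mathfrak m$, by $(\ast\ast)$ and the limit of $F_{\mu\mu}(\mathrm iy)$. The law of large numbers gives $\operatorname{Im}F_{VV}(\mathrm iy)\to(\operatorname{Im}\mathfrak m)\,\Omega_0$.

We may assume that $V^\top\Phi V$ converges locally uniformly on $\mathcal B$ along our subsequence. Proposition 4.3 and (4.3) then give
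$$c\,\Omega_0=\lim_nV^\top\Phi(E^2)V.\tag{E.6}$$

### E.5. From a random energy to a random index

Let $\varphi_j$ be a bounded continuous function of $s_j$, of the next $L$ rescaled gaps, and of the corresponding marks. Let $\chi_0\ge0$ be continuous and compactly supported, with integral one. Then
$$\frac1n\,\mathbb E\sum_{j:s_j\in J}\varphi_j=|J|\;\mathbb E\sum_j\chi_0(\xi_j)\varphi_j+o(1).$$
The sum on the right converges in law, because the limit process is simple and unbounded in both directions.

By Lemma 2.2, the mean of $\sum_j\chi_0(\xi_j)$ converges to the average of $2E\varrho(E^2)$ over $J$. This is also its mean in the limit. So $\sum_j\chi_0(\xi_j)$ is UI, and the expectations above converge.

Exhaust the bulk by countably many bulk intervals and use a diagonal argument. By Lemma 2.2, these intervals account for all but an arbitrarily small fraction of the indices.

Part (a) now follows from the Gaussianity of the $h_j$, and part (d) from the identification of $\Xi$. Part (b) follows from (E.5) with $\Omega=c\,\Omega_0$, and part (c) from (E.6). Since the initial subsequence was arbitrary, (a), (c) and (d) hold along the full sequence. ∎
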